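\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbf H}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\mathfrak S}

\title[The optimal dimension is not computable]{Discrete embeddings of
hyperbolic groups: the optimal dimension is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(n\geq4\). From any integer polynomial \(P\) we construct,
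algorithmically, a hyperbolic group that acts faithfully and convex
cocompactly on \(\HH^{n+1}\), and that admits a discrete, faithful
representation into \(\Isom(\HH^n)\) if and only if \(P\) has an integer
zero. When such a representation exists, it can be chosen convex
cocompact. Hence no algorithm decides whether a hyperbolic group is
Kleinian, or convex cocompact, in dimension \(n\), and the least dimension
of a discrete embedding is not computable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

More than fifty years ago, Andreev \cite{Andreev} characterized the
compact acute-angled polyhedra of \(\HH^3\) by finitely many explicit
inequalities. Thurston's hyperbolization theorem later reduced the
existence of a hyperbolic structure on a Haken three-manifold to
topological conditions that can be checked. No comparable criterion is
known in higher dimensions; see the survey \cite{Kapovich:2007}.

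For a Gromov hyperbolic group \(G\), let \(\kappa(G)\) be the least \(n\)
for which \(G\) has a discrete, faithful representation into
\(\Isom(\HH^n)\). Let \(\kappa_{cc}(G)\) be the least \(n\) for which
there is such a representation with convex cocompact image. Either number
is \(\infty\) if no such \(n\) exists. The basic realization problem is
the following.

\begin{question}\label{ques:main}
Given a hyperbolic group \(G\), what are \(\kappa(G)\) and
\(\kappa_{cc}(G)\)?
\end{question}

Ma--Yoon--Zheng \cite{MYZ} single out this problem. For
\(2\leq p\leq8\) they find right-angled Coxeter groups whose boundary is
the Pontryagin surface \(\Pi_p\) and for which \(\kappa_{cc}=5\). The
upper bound comes from a certified numerical search, and the lower bound
from a topological obstruction. Upper bounds for other families are given
in \cite{Kapovich:2005,DLMR}. One may hope that a good enough search,
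together with a long enough list of obstructions, would answer
Question~\ref{ques:main} for every \(G\). Our main result shows that this
is impossible.

\begin{thm}\label{thm:main}
There is an algorithm which, given \(n\geq4\) and
\(P\in\Z[y_1,\ldots,y_k]\), produces a finite presentation of a
hyperbolic group \(G_{P,n}\) such that
\[
 \kappa(G_{P,n})=\kappa_{cc}(G_{P,n})=
 \begin{cases}
  n,&\text{if \(P\) has a zero in \(\Z^k\)},\\
  n+1,&\text{otherwise}.
 \end{cases}
\]
\end{thm}

By the theorem of Davis--Putnam--Robinson and Matiyasevich
\cite{Matiyasevich}, the set of integer polynomials with no integer zero
is not recursively enumerable. We therefore obtain:

\begin{cor}\label{cor:main}
Fix \(n\geq4\).
\begin{enumerate}
\item No algorithm decides, from a finite presentation of a hyperbolic
group, whether the group is isomorphic to a discrete subgroup of
\(\Isom(\HH^n)\). This remains true if the group is known to be
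isomorphic to a convex cocompact subgroup of \(\Isom(\HH^{n+1})\).
\item The finite presentations of hyperbolic groups that are not
isomorphic to a discrete subgroup of \(\Isom(\HH^n)\) do not form a
recursively enumerable set.
\end{enumerate}
Both statements also hold with ``convex cocompact'' in place of
``discrete''. In particular, neither \(\kappa\) nor \(\kappa_{cc}\) is
computable.
\end{cor}

Statement~(2) says that every algorithmically checkable list of
obstructions to acting on \(\HH^n\) is incomplete. The corollary is not
an instance of the Adian--Rabin theorem, because every input is
hyperbolic. In that class the word problem is uniformly solvable, and so
is the isomorphism problem \cite{DG}.

We prove Theorem~\ref{thm:main} by defining a group \(G_P=G_{P,4}\) in
Subsection~\ref{subsec:group} and establishing the next two propositions.

\begin{prop}\label{prop:necessary}
If \(G_P\) admits a discrete, faithful representation into
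\(\Isom(\HH^4)\), then \(P\) has an integer zero.
\end{prop}

\begin{prop}\label{prop:sufficient}
For every \(P\), the group \(G_P\) admits a faithful convex cocompact
representation into \(\Isom(\HH^5)\). If \(P\) has an integer zero, then
it admits one into \(\Isom(\HH^4)\).
\end{prop}

The group \(G_P\) is the fundamental group of a graph of groups with
two-ended edge groups. It is assembled from two kinds of blocks. The
first is the right-angled hexagon group. Six hyperplanes of \(\HH^4\)
have a singular Gram matrix, and this one relation suffices to add and
multiply real numbers. Real arithmetic alone is decidable, so the
integers must come from the second block, a periodic strip of nearly
tangent spheres. A slightly bent strip winds into a spiral. Its two edges
are shaped like those of a jigsaw piece, and consecutive turns can
interlock only if the number of periods in a turn is close to an integer,
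up to a fixed shift. Thus discreteness detects integers of unbounded size
in a group with a fixed presentation.

For comparison, fundamental groups of closed hyperbolic three-manifolds
can be recognized from a presentation and a solution of the word problem
\cite{Manning,GMW}. The existence of a right-angled reflection
realization in the sense of \cite[\S5]{MYZ} is a semialgebraic condition,
and so is decidable in every dimension. Kapovich \cite{Kapovich:2016}
proved that discreteness of a \emph{given} two-generator subgroup of
\(\operatorname{PSL}(2,\mathbb C)\) is undecidable in the
Blum--Shub--Smale model. Our problem is different: the input is an
abstract group, and the model is the Turing machine.

Several ideas in the proof have earlier sources. Encoding polynomial
equations by configurations and by representation varieties is due to
Mn\"ev \cite{Mnev} and Kapovich--Millson \cite{KM}. Richardson
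\cite{Richardson} obtained undecidability by adjoining a periodic
function to real arithmetic. Our spirals resemble the Doyle spirals of
\cite{BDS}, and rest on J{\o}rgensen's observation \cite{Jorgensen} that
cyclic loxodromic groups can converge to a parabolic group of rank two.
The gluing argument follows the broken-geodesic method of
\cite{Gitik,BakerCooper}.

Torsion is essential to our argument, and the groups \(G_{P,n}\) are not
Coxeter groups. We leave the following open.

\begin{question}
Does Corollary~\ref{cor:main} hold for torsion-free hyperbolic groups?
Does it hold for hyperbolic Coxeter groups, when the generators are not
required to act as reflections?
\end{question}

\medskip
\noindent\textbf{Outline of the paper.}
Section~\ref{sec:prelim} introduces the two blocks and the way they are
connected. Section~\ref{sec:necessary} determines what a discrete,
faithful representation must do on each block, defines \(G_P\), and
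proves Proposition~\ref{prop:necessary}. Section~\ref{sec:sufficient}
realizes the blocks geometrically and glues them, which proves
Proposition~\ref{prop:sufficient} and the theorem. No computer
calculation is used.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic space}

We take \(\HH^n\) to be the future sheet of
\(\{\langle x,x\rangle=-1\}\) in \(\R^{n,1}\). A \emph{pole} of a
hyperplane is a unit spacelike normal vector \(v\), and
\(\{\langle x,v\rangle<0\}\) is the corresponding \emph{negative side}.
The \emph{gap} between two hyperplanes with poles \(v,v'\) is
\[
 g=|\langle v,v'\rangle|-1 .
\]
It is positive exactly when they are hyperparallel, and then \(1+g\) is
the hyperbolic cosine of their distance. If, moreover, each lies on the
negative side of the other, then \(\langle v,v'\rangle=-1-g\) and
\(v+v'\) is timelike and future-pointing. The fixed hyperplane of a
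reflection is its \emph{mirror}.

We identify \(\partial\HH^4\) with \(\R^3\cup\{\infty\}\), write points
of \(\R^3\) as \((z,h)\in\mathbb C\times\R\), and identify a hyperplane
with its boundary sphere. A ball determines the pole for which it lies on
the positive side. Externally tangent balls have
\(\langle v,v'\rangle=-1\), and \(v+v'\) is then a null vector
representing the point of tangency.

We use the following standard results; see \cite{Ratcliffe},
\cite[Chapter~3]{CDP} and \cite{Tarski}, respectively.

\begin{fact}[Margulis lemma]\label{fact:margulis}
There is \(\eta>0\) such that, in a discrete subgroup of
\(\Isom(\HH^n)\) with \(n\leq5\), the elements moving a given point by at
most \(2\eta\) generate a virtually nilpotent group.
\end{fact}

\begin{fact}[Stability of quasigeodesics]\label{fact:local}
For every \(C\) there are \(R\) and \(\lambda\) such that a path in
\(\HH^n\) whose subpaths of length at most \(R\) are
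\((1,C)\)-quasigeodesics is a \((\lambda,\lambda)\)-quasigeodesic. If an
orbit map of a finitely generated group acting on \(\HH^n\) is a
quasi-isometric embedding, then the group is hyperbolic, the kernel is
finite, and the image is discrete and convex cocompact.
\end{fact}

\begin{fact}[Tarski]\label{fact:tarski}
From a first-order formula \(\Psi(x)\) in the language of ordered rings
one can compute an integer polynomial \(f(x,u)\) such that, over \(\R\),
\(\Psi(x)\) is equivalent to \(\exists u\ f(x,u)=0\). Here \(x\) and
\(u\) are tuples.
\end{fact}

For this form of Tarski's theorem, eliminate quantifiers and negations,
replace each inequality \(q>0\) by \(\exists u\ (u^2q=1)\), and combine
equations by products and sums of squares.

\subsection{The hexagon group and the strip group}\label{subsec:blocks}

The \emph{hexagon group} is generated by involutions \(r_i\),
\(i\in\Z/6\Z\), subject to \(r_ir_{i+1}=r_{i+1}r_i\). Its \emph{ports}
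are the nine pairs of non-adjacent indices.

To define the second group, put \(\zeta=e^{i\pi/3}\). Let
\(\mathcal C\subset\Z^2\) consist of the row \(\Z\times\{0\}\) and the
translates by \(3\Z\times\{0\}\) of
\[
 (0,1),\ (0,2),\ (1,2),\qquad (2,-1),\ (2,-2),\ (1,-2).
\]
This set is connected by horizontal and vertical unit steps, and its
translates by \(\{0\}\times3\Z\) partition \(\Z^2\). Below, \(\bullet\)
marks \(\mathcal C\) and \(\circ\) marks \(\mathcal C+(0,3)\); the origin
is at the lower left.
\[
\begin{matrix}
\circ&\circ&\circ&\circ&\circ&\circ&\circ\\
\bullet&\bullet&\circ&\bullet&\bullet&\circ&\bullet\\
\bullet&\circ&\circ&\bullet&\circ&\circ&\bullet\\
\bullet&\bullet&\bullet&\bullet&\bullet&\bullet&\bullet
\end{matrix}
\]
Set
\[
 \Sigma=\{x+y\zeta:\ x,y\in\Z,\
 (\lfloor x/2\rfloor,\lfloor y/2\rfloor)\in\mathcal C\}.
\]
The following properties can be read off directly.
\begin{enumerate}
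\item[(S1)] \(\Sigma+6=\Sigma\), and the sets \(\Sigma+6j\zeta\),
\(j\in\Z\), partition \(\Z[\zeta]\).
\item[(S2)] For \(x\in\Z\), the point \(x+2\zeta\) lies in \(\Sigma\) if
\(x\equiv0,1\pmod 6\), and in \(\Sigma+6\zeta\) otherwise.
\item[(S3)] Each of \(\pm1,\pm\zeta\) equals \(b+6\zeta-a\) for some
\(a,b\in\Sigma\).
\end{enumerate}

Triangulate \(\mathbb C\) by equilateral triangles with vertex set
\(\Z[\zeta]\). Let \(K\) be the subcomplex formed by the rhombi
\(\{z,z+1,z+\zeta,z+1+\zeta\}\) with all four vertices in \(\Sigma\). Its
vertex set is \(\Sigma\), and any two of its triangles are joined by a
chain of triangles of \(K\) meeting along edges. Fix a set \(F\) of
representatives for the simplices of \(K\) modulo \(6\Z\). It is finite.

For every simplex \(\sigma\) of the triangulation, let
\(B_\sigma\subset\{h\geq0\}\) be the ball tangent to the plane \(h=0\) at
the barycenter of \(\sigma\). Its diameter is \(1\), \(1/4\) or \(1/3\)
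according as \(\sigma\) is a vertex, an edge or a triangle. Put
\(B_*=\{h\leq0\}\). Two balls resting on the plane, with diameters
\(\delta,\delta'\) and points of contact at distance \(l\), are tangent
if \(l^2=\delta\delta'\) and disjoint if \(l^2>\delta\delta'\). The least
values of \(l^2\) for distinct simplices are as follows.
\[
\begin{array}{c|ccc}
 &\text{vertex}&\text{edge}&\text{triangle}\\ \hline
\text{vertex}&1&1/4&1/3\\
\text{edge}&&1/4&1/12\\
\text{triangle}&&&1/3
\end{array}
\]
Hence all these balls have disjoint interiors. If \(f\) is a triangle of
\(K\) with vertices \(p,p',p''\), and \(e=pp'\) is one of its edges, then
each of the sets
\[
 \{*,p,p',p'',f\},\qquad \{*,p,p',e,f\}
\]
indexes five mutually tangent balls. We call these sets
\emph{quintuples}, and call two of them \emph{adjacent} if they have four
common members. The two displayed quintuples are adjacent, and so are two
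quintuples of the second kind with the same edge. Therefore any two
quintuples are joined by a chain of adjacent ones.

Let \(W\) be the free product of the groups \(\langle r_u\rangle\) of
order two, where \(u\) is \(*\) or a simplex of \(K\). The \emph{strip
group} is \(W\rtimes\langle A\rangle\), where \(A\) has infinite order,
\(Ar_\sigma A^{-1}=r_{\sigma+6}\), and \(Ar_*A^{-1}=r_*\). It is the free
product of \(\langle A\rangle\times\langle r_*\rangle\) and the groups
\(\langle r_\sigma\rangle\), \(\sigma\in F\). Among the pairs contained
in a quintuple, choose one from each \(6\Z\)-orbit. These finitely many
pairs are the \emph{ports} of the strip group.

\subsection{Networks}\label{subsec:networks}

A \emph{block} is a copy of the hexagon group or of the strip group. We
write either as \(W\rtimes\langle A\rangle\), with \(A=1\) for the
hexagon. The \emph{group of a port} \(\{u,u'\}\) is the infinite dihedral
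group \(\langle r_u,r_{u'}\rangle\), with one exception: for the hexagon
port \(\{i-1,i+1\}\) it is
\(\langle r_{i-1},r_{i+1}\rangle\times\langle t\rangle\), where
\(t=r_i\). Put
\[
 E=\langle r,r'\mid r^2,r'^2\rangle\times\Sym_4 .
\]
Each port group embeds in \(E\) with finite index by
\(r_u\mapsto r\), \(r_{u'}\mapsto r'\), and \(t\mapsto(12)\).

\begin{definition}
A \emph{network} is a finite connected bipartite graph of groups of the
following form. Vertices of one kind are called \emph{variables} and
carry \(E\). Vertices of the other kind carry blocks. A block has one
edge for each of its ports. This edge carries the port group, embedded as
above in the group of a variable. Every variable is joined to at least
one hexagon.
\end{definition}

Several ports of a block may be joined to the same variable. All our
hexagons will have a \emph{type} \((a,b,c,d)\), where \(a,b,c,d\) are
variables, not necessarily distinct. This means that the ports are joined
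as follows:
\[
\begin{array}{c|c|c|c}
a&b&c&d\\ \hline
\{1,5\},\{3,5\},\{4,2\},\{6,2\}&\{1,3\},\{4,6\}&\{1,4\},\{3,6\}&\{5,2\}
\end{array}
\]

\section{Proof of Proposition~\ref{prop:necessary}}\label{sec:necessary}

\subsection{Values of the variables}

\begin{lemma}\label{lem:reflections}
The group \(E\) has no discrete, faithful representation into
\(\Isom(\HH^3)\). If \(\rho\) is a discrete, faithful representation of
the fundamental group of a network into \(\Isom(\HH^4)\), then at each
variable \(\rho(r)\) and \(\rho(r')\) are reflections with hyperparallel
mirrors.
\end{lemma}

\begin{proof}
Every real representation of \(\Sym_4\) of dimension at most two kills
the Klein four-group. So the fixed set of \(\Sym_4\) is a non-empty
totally geodesic subspace of codimension at least three. The infinite
group \(\langle r,r'\rangle\) acts properly on it, which is impossible in
\(\HH^3\).

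In \(\HH^4\) the fixed set must be a line, which \(r\) and \(r'\) reverse
about distinct points. The normal representation of \(\Sym_4\) is
faithful of dimension three, hence irreducible, so \(r\) acts on it by
\(\pm1\). If the sign were negative, \(\rho(r)\) would have a single
fixed point, and \(r\) would have finite centralizer. But \(r\) is
conjugate to a hexagon generator \(r_i\), which commutes with the
infinite group \(\langle r_{i-1},r_{i+1}\rangle\). Thus \(\rho(r)\) is
the reflection in a hyperplane orthogonal to the line. The same holds for
\(r'\).
\end{proof}

The gap between these two mirrors is the \emph{value} of the variable.
It is positive, and we denote it by the same letter as the variable.
Every generator \(r_u\) of a block belongs, up to conjugacy, to a port.
So it acts as a reflection, and the gap of each port is the value of the
variable to which the port is joined.

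\subsection{Arithmetic with hexagons}\label{subsec:hexagons}

Define
\begin{equation}\label{eq:Delta}
 \Delta(a,b,c,d)=(1+c-b)(2+d)-2(1+a)^2 .
\end{equation}

\begin{lemma}\label{lem:hexagon}
Let \(\rho\) be as in Lemma~\ref{lem:reflections}, and consider a hexagon
of type \((a,b,c,d)\).
\begin{enumerate}
\item If \(b=c=d\), then \(a<1/4\).
\item If \(a,b,c,d<1/4\), then \(\Delta(a,b,c,d)=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Mirrors with adjacent indices are orthogonal, and the other pairs are
hyperparallel. The mirrors \(i+2,i+3,i+4\) have connected union, so they
lie on one side of mirror \(i\). Choose the pole \(v_i\) that makes this
side negative. In the order \(1,3,5,4,6,2\), the Gram matrix is
\begin{equation}\label{eq:gram}
\begin{pmatrix}M&-D\\-D&M\end{pmatrix},\qquad
M=\begin{pmatrix}1&-1-b&-1-a\\-1-b&1&-1-a\\-1-a&-1-a&1\end{pmatrix},
\end{equation}
where \(D=\operatorname{diag}(1+c,1+c,1+d)\). The triples
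\((v_i+v_{i+3})\) and \((v_i-v_{i+3})\), \(i=1,3,5\), are orthogonal to
each other and have Gram matrices \(2(M-D)\) and \(2(M+D)\). Splitting
off the eigenvector \((1,-1,0)\) gives
\begin{equation}\label{eq:dets}
\begin{aligned}
 \det(M-D)&=(1+b-c)\bigl((1+b+c)d-2(1+a)^2\bigr),\\
 \det(M+D)&=(3+b+c)\,\Delta(a,b,c,d).
\end{aligned}
\end{equation}
Since \(v_1+v_4\) is timelike, \(\det(M-D)\leq0\leq\det(M+D)\).

If \(b=c=d\), these inequalities read
\((1+2d)d\leq2(1+a)^2\leq2+d\). Thus \(d\leq1\) and
\((1+a)^2\leq3/2\), which proves~(1). In case~(2) we have
\(\det(M-D)\neq0\). Six vectors of \(\R^{4,1}\) are linearly dependent,
so \(\det(M+D)=0\).
\end{proof}

A \emph{system} is a finite list of equations \(\Delta(a,b,c,d)=0\) whose
arguments are variables. It is \emph{connected} if its incidence graph of
variables and equations is connected.

\begin{lemma}\label{lem:arithmetic}
From \(Q\in\Z[x_1,\ldots,x_l]\), \(l\geq2\), one can compute a connected
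system, whose variables include \(x_1,\ldots,x_l\), such that:
\begin{enumerate}
\item every positive solution satisfies \(Q=0\);
\item every sequence of positive zeros of \(Q\) tending to \(0\) extends,
after finitely many terms are dropped, to a sequence of positive
solutions tending to \(0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Call a relation among positive numbers \emph{expressible} if some system
has properties (1) and (2) for it. The identities
\[
 \Delta(x,x,y,y)=(y-2x)(x+y+3),\qquad
 \Delta(x,x,x,y)=y-4x-2x^2
\]
show that \(y=2x\) and \(y=4x+2x^2\) are expressible. With new variables
\(a,d\), the equations
\[
 \Delta(a,z,x,d)=\Delta(a,y,w,d)=0
\]
imply \(x+y=z+w\). Conversely, a small positive solution of \(x+y=z+w\)
extends by \(a=x+z\) and \(d=2(1+a)^2/(1+x-z)-2\), which are small and
positive. So this relation is expressible.

Now \(z=x+y\) is expressed by \(x+y=w+w\) and \(z=2w\). Using addition,
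\(z=x^2\) is expressed by \(4x+2z=4x+2x^2\), and then \(z=xy\) by
\((x+y)^2=x^2+y^2+2z\). Thus \(y=q(x_1,\ldots,x_l)\) is expressible for
every nonzero polynomial \(q\) with nonnegative integer coefficients and
no constant term.

Write \(x_1Q=Q_+-Q_-\), where \(Q_\pm\) have nonnegative coefficients and
no constant term. Impose the two relations
\(y=x_1+\cdots+x_l+Q_\pm\) with the same new variable \(y\). Every
variable is then connected to \(y\).
\end{proof}

\subsection{Integers from strips}\label{subsec:strips}

Call a representation of the strip group into \(\Isom(\HH^4)\)
\emph{admissible} if it is discrete and faithful and every \(r_u\) acts
as a reflection. Two of the \(r_u\) generate an infinite group, and three
generate a group that is not virtually nilpotent. By
Fact~\ref{fact:margulis}, the mirrors of the \(r_u\) in an admissible
representation therefore satisfy:
\begin{equation}\label{eq:separation}
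\text{no two of them meet in \(\HH^4\), and no three meet a ball of
radius \(\eta\).}
\end{equation}
Hyperplanes bounded by tangent spheres come arbitrarily close to each
other. So \eqref{eq:separation} has the following consequence.
\begin{quote}
(\(\dagger\)) In a sequence of admissible representations, the mirrors of
three distinct generators cannot converge to spheres \(S,S,S'\) with
\(S'\) tangent to \(S\).
\end{quote}
The generators in (\(\dagger\)) may vary along the sequence.

For \(0<\eps<1/100\), an \emph{\(\eps\)-configuration} \(\mathbf c\)
consists of a number \(\mu\in\mathbb C\) with \(0<|\mu-1|\leq\eps\) and
of spheres \(S_\sigma\subset\R^3\), \(\sigma\in F\), whose centers and
radii are within \(\eps\) of those of \(B_\sigma\). It defines a
representation \(\rho_{\mathbf c}\) of the strip group. Here \(r_\sigma\)
acts by inversion in \(S_\sigma\), the generator \(r_*\) acts by
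reflection in \(h=0\), and
\[
 A(z,h)=(\mu z+6,\ |\mu|h).
\]
Put \(S_{\sigma+6l}=A^lS_\sigma\). For each fixed simplex \(\sigma\) of
\(K\), the sphere \(S_\sigma\) is within \(O(\eps)\) of
\(\partial B_\sigma\). In particular, the gaps of the ports are
\(O(\eps)\).

\begin{lemma}[Rigidity]\label{lem:rigidity}
Let \(\eps\) be sufficiently small. If an admissible representation
\(\rho\) and an \(\eps\)-configuration \(\mathbf c\) have the same
positive gap at every port, then \(\rho\) is conjugate to
\(\rho_{\mathbf c}\).
\end{lemma}

\begin{proof}
Fix a quintuple \(\mathcal Q_0\), and a finite family of quintuples,
connected under adjacency, that covers \(F\) and contains
\(\mathcal Q_0\) and \(\mathcal Q_0+6\).

The five mirrors of \(\rho\) indexed by a quintuple are at mutual
distances \(O(\sqrt\eps)\). None separates two others, since all three
would then meet a ball of radius \(\eta\). They therefore have unique
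poles for which each lies on the negative side of the others. The Gram
matrix of these poles equals that of the corresponding five balls of
\(\mathbf c\). It is close to the matrix with \(1\) on the diagonal and
\(-1\) elsewhere, and so is nonsingular. After conjugating \(\rho\), we
may assume that the poles for \(\rho\) and \(\mathbf c\) agree on
\(\mathcal Q_0\).

Suppose they agree on a quintuple of the family, and that an adjacent one
is obtained by replacing \(u\) with \(u'\). The four common mirrors keep
their poles, which span a nondegenerate four-dimensional subspace. The
pole of \(u'\) is a unit vector with prescribed inner products with these
four, so there are at most two possibilities for it. When \(\eps=0\) they
are the poles of \(B_{u'}\) and \(B_u\). For small \(\eps\), one is the
pole of \(u'\) in \(\mathbf c\), and the other tends to the pole of
\(B_u\) as \(\eps\to0\). The second is excluded by (\(\dagger\)), applied
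to \(u\), \(u'\) and a common member.

Hence the poles agree on the whole family. Finally, \(\rho(A)\) and
\(\rho_{\mathbf c}(A)\) both carry the basis of poles of \(\mathcal Q_0\)
to that of \(\mathcal Q_0+6\), so they are equal.
\end{proof}

Given \(\mu\), let \(L=\log\mu\) be the principal value and set
\[
 \omega=-\frac{2\pi i}{L},\qquad Z=-\frac{i}{\mu-1}-\frac i2 .
\]
The number \(Z\) is a rational function of \(\mu\), and the expansion of
\(1/(e^L-1)\) gives
\begin{equation}\label{eq:Z}
 2\pi Z=\omega+O(|L|).
\end{equation}
Let \(l,j\in\Z\) and \(w=l+j\omega\). Then \(\mu^l=e^{wL}\), and
\(A^l\) sends \(z\) to \(\mu^lz+6(\mu^l-1)/(\mu-1)\). Therefore
\begin{equation}\label{eq:return}
 A^l(z,h)=(z+6w,h)+O(|L|)
\end{equation}
as long as \(w\), \(z\) and \(h\) remain bounded.

\begin{lemma}[Integrality]\label{lem:integer}
There are positive rational numbers \(\eps_0<1/100\) and \(C_0\), and an
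open interval \(I\ni\sqrt3/(4\pi)\) with rational endpoints, with the
following property. Let \(\eps\leq\eps_0\), and let \(\mathbf c\) be an
\(\eps\)-configuration such that \(\operatorname{Im}Z\in I\) and
\(\rho_{\mathbf c}\) is admissible. Then, for some \(m\in\Z\),
\[
 |2\pi Z-m-\zeta|\leq C_0\eps .
\]
\end{lemma}

\begin{proof}
Choose \(m\in\Z\) so that \(s=6(\omega-m-\zeta)\) satisfies
\(|\operatorname{Re}s|\leq3\). By \eqref{eq:Z}, \(\operatorname{Im}s\)
tends to \(0\) as \(\eps_0\) and the length of \(I\) tend to \(0\). Also
\(|m|\to\infty\), because \(|\omega|\to\infty\). Fix vertices
\(a,b\in\Sigma\). Then \(S_a\) and \(A^{-m}S_b\) are the mirrors of
distinct generators. By \eqref{eq:return}, they are within \(O(\eps)\) of
the spheres of diameter \(1\) resting on the plane at
\begin{equation}\label{eq:two}
 a\qquad\text{and}\qquad b+6\zeta+s .
\end{equation}

We claim that \(|s|\leq1/2\) once \(\eps_0\) and \(I\) are small enough.
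Otherwise there is a sequence of configurations along which \(s\)
converges to a real number \(s_\infty\) with \(0<|s_\infty|\leq3\). If
\(s_\infty>0\), take \(x=0\) and \(x'\in\{-1,-2,-3\}\); if
\(s_\infty<0\), take \(x=1\) and \(x'\in\{2,3,4\}\). In both cases we can
arrange that \(|x'+s_\infty-x|<1\). By (S2), we may use
\(a=x+2\zeta\) and \(b+6\zeta=x'+2\zeta\) in \eqref{eq:two}. The two
limiting spheres either cross or coincide. Crossing contradicts
\eqref{eq:separation}. Coincidence contradicts (\(\dagger\)), with
\(r_*\) as the third generator. This proves the claim.

Some \(e\in\{\pm1,\pm\zeta\}\) satisfies
\(\operatorname{Re}(\bar es)\leq-|s|/2\). By (S3), we may choose \(a,b\)
from a fixed finite list so that \(b+6\zeta-a=e\). The two mirrors have
radii \(1/2+O(\eps)\), and their centers are at distance
\(|e+s|+O(\eps)\). They are not nested, since \(|e+s|\geq1/2\), and they
do not cross. Hence
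\[
 1-O(\eps)\leq|e+s|^2\leq1-|s|+|s|^2\leq1-|s|/2 .
\]
Thus \(s=O(\eps)\), and \eqref{eq:Z} completes the proof.
\end{proof}

We fix \(\eps_0\), \(C_0\) and \(I\), with \(\eps_0\) small enough for
Lemma~\ref{lem:rigidity}. These rational data do not depend on \(P\).
They are constants of the algorithm, and their values will not be needed.

\subsection[The group GP]{The group \texorpdfstring{\(G_P\)}{GP}}
\label{subsec:group}

Let \(P\in\Z[y_1,\ldots,y_k]\). Take \(k+1\) strips, numbered from \(0\)
to \(k\), and let \(g\) be a tuple with one variable for each of their
ports. Let \(\Phi(g)\) be the following statement.

\begin{quote}
There are \(\eps\in(0,\eps_0]\) and \(\eps\)-configurations
\(\mathbf c_0,\ldots,\mathbf c_k\), with port gaps \(g\) and with
\(\operatorname{Im}Z_i\in I\), such that for all \(\varpi\in[3,4]\) and
\(x_0,\ldots,x_k\in\R\),
\[
 \max_i|2\varpi Z_i-x_i-\zeta|\leq C_0\eps
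 \ \Longrightarrow\ |P(x_1-x_0,\ldots,x_k-x_0)|<1 .
\]
\end{quote}

The quantified variable \(\varpi\) takes the place of the transcendental
number \(\pi\). The balls \(B_\sigma\) have algebraic centers and radii,
and the port gaps and \(Z\) are semialgebraic functions of a
configuration. So \(\Phi\) is a first-order formula over \(\R\),
computable from \(P\). Introduce two more variables \(\xi,\xi'\), and let
\[
 \Psi(g,\xi,\xi')\ :\qquad \Phi(g)\quad\text{or}\quad \xi'=3\xi .
\]
The second alternative will be available in \(\HH^5\) but not in
\(\HH^4\).

Fact~\ref{fact:tarski} converts \(\Psi\) to the form
\(\exists u\ f(g,\xi,\xi',u)=0\). Substitute \(u_i=(p_i-q_i)/\tau\) and
clear denominators to obtain an integer polynomial
\(Q(g,\xi,\xi',p,q,\tau)\). Every positive zero of \(Q\) satisfies
\(\Psi\). Conversely, a positive solution of \(\Psi\) extends to positive
zeros of \(Q\) with \(p,q,\tau\) arbitrarily small: take \(\tau\) small,
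\(q_i=\tau(1+|u_i|)\) and \(p_i=q_i+\tau u_i\). Let \(\mathcal S\) be the
system associated with \(Q\) by Lemma~\ref{lem:arithmetic}. Then:
\begin{enumerate}
\item[(A1)] every positive solution of \(\mathcal S\) satisfies \(\Psi\);
\item[(A2)] every sequence of positive solutions of \(\Psi\) tending to
\(0\) eventually extends to a sequence of positive solutions of
\(\mathcal S\) tending to \(0\).
\end{enumerate}

\begin{definition}\label{def:GP}
Consider the network whose variables are those of \(\mathcal S\),
together with a new variable \(x^*\) for each variable \(x\) of
\(\mathcal S\). Its blocks are:
\begin{enumerate}
\item a hexagon of type \((a,b,c,d)\) for each equation
\(\Delta(a,b,c,d)=0\) of \(\mathcal S\);
\item a hexagon of type \((x,x^*,x^*,x^*)\) for each variable \(x\) of
\(\mathcal S\);
\item one hexagon of type \((\xi,\xi,\xi',\xi')\);
\item the \(k+1\) strips, with their ports joined to the variables \(g\).
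\end{enumerate}
The group \(G_P\) is the fundamental group of this network.
\end{definition}

Every step is effective, so a finite presentation of \(G_P\) is
computable from \(P\).

\begin{proof}[Proof of Proposition~\ref{prop:necessary}]
Let \(\rho\colon G_P\to\Isom(\HH^4)\) be discrete and faithful. By
Lemma~\ref{lem:reflections}, every variable has a positive value.
Lemma~\ref{lem:hexagon}(1), applied to the hexagons in~(2), shows that
the variables of \(\mathcal S\) have values less than \(1/4\). By
Lemma~\ref{lem:hexagon}(2), these values solve \(\mathcal S\), and the
hexagon in~(3) gives \(\xi'=2\xi\). Hence \(\Phi(g)\) holds, by (A1).

Let \(\eps,\mathbf c_0,\ldots,\mathbf c_k\) be as in \(\Phi(g)\). The
restriction of \(\rho\) to the \(i\)-th strip is admissible and has the
same port gaps as \(\mathbf c_i\). By Lemma~\ref{lem:rigidity},
\(\rho_{\mathbf c_i}\) is admissible. Lemma~\ref{lem:integer} gives
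integers \(m_i\) with \(|2\pi Z_i-m_i-\zeta|\leq C_0\eps\). Taking
\(\varpi=\pi\) and \(x_i=m_i\), we find that the integer
\(P(m_1-m_0,\ldots,m_k-m_0)\) has absolute value less than \(1\). It is
therefore zero.
\end{proof}

\section{Proofs of Proposition~\ref{prop:sufficient} and
Theorem~\ref{thm:main}}\label{sec:sufficient}

Until the proof of Theorem~\ref{thm:main}, the dimension \(n\) is \(4\)
or \(5\).

\subsection{Realizations of the blocks}

\begin{definition}
A \emph{realization} of a block in \(\HH^n\) is a representation in which
each \(r_u\) is a reflection with a chosen pole \(v_u\), such that:
\begin{enumerate}
\item for \(u\neq u'\), we have \(\langle v_u,v_{u'}\rangle=0\) if
\(r_u\) and \(r_{u'}\) commute, and \(\langle v_u,v_{u'}\rangle<-1\)
otherwise;
\item the polyhedron
\(\mathcal D=\{x\in\HH^n:\langle x,v_u\rangle\leq0\text{ for all }u\}\)
has non-empty interior;
\item for the strip, \(A\) is loxodromic, \(Av_*=v_*\),
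\(Av_\sigma=v_{\sigma+6}\), and the fixed points of \(A\) lie outside the
closure of the positive side of each \(v_\sigma\).
\end{enumerate}
The \emph{axis} of a port is the line perpendicular to its two mirrors.
The images of these lines under the block are also called \emph{axes}.
\end{definition}

\begin{lemma}\label{lem:realization}
A realization has the following properties.
\begin{enumerate}
\item It is discrete, faithful and convex cocompact.
\item The stabilizer of the axis of a port is the port group, and the
axes of different ports lie in different orbits.
\item Every point of an axis is a nonnegative linear combination of the
\(v_u\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(Y\) be the pair of fixed points of \(A\) for the strip, and the
empty set for the hexagon. The group \(\langle A\rangle\) acts properly
and cocompactly on \((\HH^n\cup\partial\HH^n)\setminus Y\), and the walls
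of \(\mathcal D\) are locally finite there. By Poincar\'e's theorem
\cite{Vinberg}, \(W\) acts faithfully and discretely, and \(\mathcal D\)
meets each \(W\)-orbit exactly once. The stabilizer in \(W\) of a point
of \(\mathcal D\) is generated by the reflections in the walls through
it. Since \(A\) preserves \(\mathcal D\), the whole block acts faithfully
and discretely.

The walls through an ideal point of \(\mathcal D\) outside \(Y\) are
pairwise orthogonal. A neighborhood of this point is therefore covered by
the translates of \(\mathcal D\) under a finite group fixing it. An orbit
meets \(\mathcal D\) in a single \(\langle A\rangle\)-orbit, which
accumulates only on \(Y\). So the point is not a limit point. It follows
that the convex hull of the limit set meets \(\mathcal D\) in a set that
is compact modulo \(\langle A\rangle\). This proves~(1).

For a port \(p=\{u,u'\}\), let \(J_p\) be the segment of its axis between
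the two mirrors. Its points have the form \(\alpha v_u+\beta v_{u'}\)
with \(\alpha,\beta>0\). Hence \(J_p\subset\mathcal D\), and \(J_p\)
meets no further wall except the mirror of \(t\), when \(t\) is present,
which contains it. Thus the mirrors of \(W\) transverse to the axis cut
it into the \(\langle r_u,r_{u'}\rangle\)-translates of \(J_p\).

Suppose an element of the block carries the axis of \(p\) to that of a
port \(q\). After multiplication by an element of the group of \(q\), it
carries \(J_p\) to \(J_q\). Write it as \(wA^l\) with \(w\in W\). Both
\(A^lJ_p\) and \(J_q\) lie in \(\mathcal D\), so they coincide and \(w\)
fixes them pointwise. By the choice of ports, \(p=q\) and \(A^l=1\), and
\(w\) is \(1\) or \(t\). This proves~(2).

Every axis is a union of \(W\)-translates of segments \(A^lJ_p\). So
for~(3) it suffices to see that \(wx-x\) is a nonnegative combination of
poles whenever \(x\in\mathcal D\) and \(w\in W\). If \(w=w'r_u\) is
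reduced, then \(wx=w'x-2\langle x,v_u\rangle w'v_u\), and \(w'v_u\) is a
positive root \cite[\S4.2]{BB}. Induction on length finishes the proof.
\end{proof}

Given a port \(\{u,u'\}\) and an index \(a\neq u,u'\), put
\[
 s_a=\max\{1,\,-\langle v_a,v_u+v_{u'}\rangle\}.
\]
A sequence of realizations of a block is \emph{degenerating} if all port
gaps tend to \(0\) and there is a constant \(C\) such that eventually,
for every port \(\{u,u'\}\),
\begin{equation}\label{eq:bounded}
 |\langle v_a,v_b\rangle|\leq Cs_as_b
 \qquad\text{for all }a,b\notin\{u,u'\}.
\end{equation}

\begin{lemma}\label{lem:hexagonexists}
Let \(a,b,c,d>0\) be sufficiently small. The hexagon has a realization
with Gram matrix \eqref{eq:gram} in \(\HH^4\) if \(\Delta(a,b,c,d)=0\),
and in \(\HH^5\) if \(\Delta(a,b,c,d)>0\). A sequence of these with
\(a,b,c,d\to0\) is degenerating.
\end{lemma}

\begin{proof}
At \(a=b=c=d=0\), the eigenvalues of \(M-D\) are \(-2,1,1\), and those of
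\(M+D\) are \(0,3,3\). By \eqref{eq:dets}, a nearby matrix
\eqref{eq:gram} has rank five and signature \((4,1)\) if \(\Delta=0\),
and has signature \((5,1)\) if \(\Delta>0\). So it is the Gram matrix of
vectors \(v_i\) in \(\R^{4,1}\) or \(\R^{5,1}\). Their sum has negative
inner product with each \(v_i\), and hence is timelike. After a change of
all signs if necessary, it represents an interior point of
\(\mathcal D\). The Gram matrices are bounded, which gives
\eqref{eq:bounded}.
\end{proof}

For \(\eps<1/100\) and a large integer \(m\), let \(\mathbf c(\eps,m)\)
be the \(\eps\)-configuration in which
\[
 \mu=\exp\Bigl(-\frac{2\pi i}{m+\zeta}\Bigr),
\]
and \(S_\sigma\), for \(\sigma\in F\), bounds the ball \(B'_\sigma\)
concentric with \(B_\sigma\) whose radius is smaller by \(\eps\). Thus
\(\omega=m+\zeta\).

\begin{lemma}\label{lem:stripexists}
If \(m\) is sufficiently large in terms of \(\eps\), then
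\(\mathbf c(\eps,m)\) defines a realization of the strip in \(\HH^4\). A
sequence of these with \(\eps\to0\) is degenerating.
\end{lemma}

\begin{proof}
Since \(|\mu|\neq1\), the map \(A\) is loxodromic, with fixed points
\(\infty\) and \((z_0,0)\), where \(z_0=-6/(\mu-1)\). The balls
\(A^lB'_\sigma\) lie in \(\{h>0\}\), so they avoid these points and
\(B_*\).

Suppose that \(A^lB'_\sigma\), with \(\sigma\in F\), meets a fixed
bounded set. The map \(A^l\) displaces \(z\) by \((\mu^l-1)(z-z_0)\), and
\(|z_0|\) is comparable to \(1/|L|\). Hence \(\mu^l-1=O(|L|)\). So there
is \(j\in\Z\) with \(lL-2\pi ij=O(|L|)\); that is,
\(w=l+j\omega\) is bounded. Moreover \(w\in\Z[\zeta]\), and \(w=0\) only
if \(l=0\). By \eqref{eq:return},
\begin{equation}\label{eq:near}
 A^lB'_\sigma\ \text{ is within }O(1/m)\text{ of }\ B'_\sigma+6w,
\end{equation}
with a constant independent of \(\eps\).

Let \(\sigma'\in F\). By (S1), \(\sigma+6w=\sigma'\) only when \(w=0\)
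and \(\sigma=\sigma'\). In every other case \(B'_\sigma+6w\) and
\(B'_{\sigma'}\) are at distance at least \(2\eps\). Thus, for large
\(m\), the closed balls \(A^lB'_\sigma\) are pairwise disjoint, and we
have a realization.

Now let \(\eps\to0\). The port gaps tend to \(0\). For
\eqref{eq:bounded} it suffices to bound \(\|v_a\|/s_a\), where
\(\|\cdot\|\) is a fixed Euclidean norm. Suppose this ratio tends to
infinity along a subsequence, for some choice of indices \(a\). Then
\(\|v_a\|\to\infty\), and \(v_a/\|v_a\|\) subconverges to a null vector
orthogonal to the limit of \(v_u+v_{u'}\). That limit is the null vector
of the point \(B_u\cap B_{u'}\in\R^3\). So the spheres \(S_a\) shrink to
this point. But by \eqref{eq:near}, those that meet a fixed bounded set
eventually have radius at least \(1/10\). This is a contradiction.
\end{proof}

\subsection{Discreteness and faithfulness}

For a port \(\{u,u'\}\) with axis \(\ell\), let \(N\) be the positive
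definite space \(\{v_u,v_{u'}\}^\perp\). The \emph{direction} of a point
\(x\notin\ell\) is its orthogonal projection to \(N\), rescaled to unit
length. It is the initial vector of the perpendicular from \(\ell\) to
\(x\).

\begin{lemma}\label{lem:directions}
Along a degenerating sequence:
\begin{enumerate}
\item the infimum of the distances between distinct axes tends to
infinity;
\item for each port there are unit vectors \(\nu\in N\), fixed by \(t\)
when \(t\) is present, such that the directions of all points of all
other axes are uniformly within \(o(1)\) of \(\nu\).
\end{enumerate}
\end{lemma}

\begin{proof}
Every axis carries a conjugate of some \(r_ur_{u'}\). This is a
translation without rotation, and its length tends to \(0\). If two axes
stayed at bounded distance, both translations would eventually move a
common point by less than \(2\eta\). By Fact~\ref{fact:margulis} they
would generate an elementary discrete group, and the axes would coincide.
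This proves~(1).

Fix a port \(\{u,u'\}\) with gap \(g\), and put \(e_\pm=v_u\pm v_{u'}\).
These vectors are orthogonal, with \(\langle e_+,e_+\rangle=-2g\) and
\(\langle e_-,e_-\rangle=4+2g\). Let \(a,b\) index generators outside the
port group. Then \(s_a=-\langle v_a,e_+\rangle\) and
\(|\langle v_a,e_-\rangle|\leq s_a\). The projections \(n_a,n_b\) of
\(v_a,v_b\) to \(N\) satisfy
\[
 \langle n_a,n_b\rangle=\langle v_a,v_b\rangle+\frac{s_as_b}{2g}
 -\frac{\langle v_a,e_-\rangle\langle v_b,e_-\rangle}{4+2g}.
\]
Put \(\nu_a=\sqrt{2g}\,n_a/s_a\). By \eqref{eq:bounded},
\(\langle\nu_a,\nu_b\rangle=1+O(g)\). If \(t\) is present, with pole
\(v_t\in N\), then also \(\langle\nu_a,v_t\rangle=O(\sqrt g)\). So all
the \(\nu_a\) lie within \(O(\sqrt g)\) of one unit vector \(\nu\), which
can be chosen orthogonal to \(v_t\).

By Lemma~\ref{lem:realization}(3), a point \(x\) of an axis projects to
\[
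 \lambda\nu+\tau v_t+O(\lambda\sqrt g),\qquad\lambda,\tau\geq0,
\]
where the middle term is absent if there is no \(t\). If \(t\) is
present, then \(tx\) also lies on an axis. It has an expression of the
same form, with coefficients \(\lambda',\tau'\geq0\), and its projection
also equals \(\lambda\nu-\tau v_t+O(\lambda\sqrt g)\). Comparing
components along \(\nu\) gives \(\lambda'=O(\lambda)\). Comparing
components along \(v_t\) then gives \(\tau+\tau'=O(\lambda\sqrt g)\). In
all cases the projection of \(x\) is \(\lambda(\nu+O(\sqrt g))\), which
proves~(2).
\end{proof}

\begin{prop}[Gluing]\label{prop:gluing}
Let \(G\) be the fundamental group of a network. Suppose we are given a
sequence of assignments of positive values to the variables. Suppose that
each block has a degenerating sequence of realizations in \(\HH^n\) whose
port gaps are the assigned values. Then \(G\) admits a faithful convex
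cocompact representation into \(\Isom(\HH^n)\).
\end{prop}

\begin{proof}
Let \(\Sym_4\) act on \(\R^{n-1}=\R^3\oplus\R^{n-4}\) as the symmetry
group of a regular tetrahedron in the first summand, so that \((12)\) is
a reflection. For each edge \(e\) of the network choose a unit vector
\(p_e\in\R^{n-1}\). We require that its stabilizer be
\(\langle(12)\rangle\) if the port group contains \(t\), and trivial
otherwise, and that different edges give different orbits. Let
\(\alpha>0\) be the least angle between distinct points in the union of
these orbits. These choices do not depend on the term of the sequence.

Fix a term. At a variable, let \(r,r'\) act as reflections whose gap is
the assigned value, with poles chosen so that each mirror lies on the
negative side of the other. Let \(\Sym_4\) fix these poles and act on
their orthogonal complement \(\R^{n-1}\) as above. For each edge \(e\)
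choose an isometry of \(\HH^n\) that carries \(v_u,v_{u'}\) to the poles
of \(r,r'\), carries the vector \(\nu\) of Lemma~\ref{lem:directions} to
\(p_e\), and carries \(v_t\), if present, to a pole of \((12)\). It
conjugates one representation of the edge group to the other. These
isometries therefore assemble the vertex representations into a
representation \(\rho\) of \(G\), faithful on every vertex group.

Let \(T\) be the Bass--Serre tree. The construction assigns,
equivariantly, a line to each variable vertex of \(T\) and a copy of a
realization to each block vertex. By Lemma~\ref{lem:realization}(2), the
edges at a block vertex correspond bijectively to the axes of that copy.
The edges at a variable vertex correspond to distinct points of the
orbits \(\Sym_4p_e\), and these points are the vectors \(\nu\) of the
adjacent copies. Given \(R\), Lemma~\ref{lem:directions} lets us choose
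the term of the sequence so that:
\begin{enumerate}
\item[(i)] distinct axes of one copy are at distance at least \(R\);
\item[(ii)] if two copies are adjacent to the same variable vertex, with
line \(\ell\), then the directions from \(\ell\) to other axes of the
first copy make an angle at least \(\alpha/2\) with those to other axes
of the second.
\end{enumerate}

Fix a variable vertex of \(T\) and a point \(o\) on its line. For
\(\gamma\in G\), let \(\ell_0,\ldots,\ell_q\) be the lines met along the
geodesic of \(T\) from this vertex to its \(\gamma\)-translate. Join
\(o\) to \(\rho(\gamma)o\) by the path that alternately follows
\(\ell_i\) and the common perpendicular from \(\ell_i\) to
\(\ell_{i+1}\).

Consider two points of this path, one on each of the perpendiculars
ending on \(\ell_i\); either may instead lie on the segment of \(\ell_i\)
between them. Let \(a,b\) be their distances from \(\ell_i\), let \(c\)
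be the distance between their projections to \(\ell_i\), and let \(d\) be
their distance from each other. By~(ii), for some
\(\theta\in[\alpha/2,\pi]\),
\[
\begin{aligned}
 \cosh d&=\cosh a\cosh b\cosh c-\sinh a\sinh b\cos\theta\\
 &\geq(1-\cos(\alpha/2))\cosh a\cosh b\cosh c .
\end{aligned}
\]
Thus \(d\geq a+b+c-C\), where \(C\) depends only on \(\alpha\). By~(i),
every subpath of length at most \(R\) is a \((1,C)\)-quasigeodesic.
Choose \(R\) as in Fact~\ref{fact:local}. Then all our paths are uniform
quasigeodesics.

Let \(X\) be the length space obtained from the convex hulls of the limit
sets of the copies by gluing them along axes according to \(T\). Each
line belongs to finitely many hulls, and the axes in one hull are
\(R\)-separated. By Lemma~\ref{lem:realization}(1), \(X\) is proper and
\(G\) acts on it properly and cocompactly. The paths above lift to \(X\).
By the \v{S}varc--Milnor lemma, the word length of \(\gamma\) is
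therefore bounded by an affine function of the distance from \(o\) to
\(\rho(\gamma)o\). So the orbit map is a quasi-isometric embedding, and
by Fact~\ref{fact:local} the image of \(\rho\) is convex cocompact and
its kernel is finite. A finite subgroup of \(G\) fixes a vertex of \(T\),
so the kernel is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sufficient}]
Suppose first that \(P(a_1,\ldots,a_k)=0\) with \(a_i\in\Z\), and put
\(a_0=0\). Let \(\eps\to0\). For each \(\eps\), choose an integer \(m\)
so large that every \(\mathbf c_i=\mathbf c(\eps,m+a_i)\) is a
realization and satisfies
\[
 \operatorname{Im}Z_i\in I,\qquad |2\pi Z_i-m-a_i-\zeta|\leq\eps .
\]
This is possible by Lemma~\ref{lem:stripexists} and \eqref{eq:Z}. Let
\(g\) be the tuple of port gaps. It is positive and tends to \(0\).

We check \(\Phi(g)\). Suppose that
\(|2\varpi Z_i-x_i-\zeta|\leq C_0\eps\) for all \(i\). Taking imaginary
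parts gives \(\varpi/\pi=1+O(\eps)\). Consequently
\[
 x_i-x_0=2\varpi(Z_i-Z_0)+O(\eps)=a_i+O(\eps),
\]
with constants depending on the \(a_i\) but not on \(m\). For small
\(\eps\) it follows that \(|P(x_1-x_0,\ldots,x_k-x_0)|<1\), as required.

Put \(\xi=\eps\) and \(\xi'=2\eps\). By (A2), these values extend to
positive solutions of \(\mathcal S\) tending to \(0\). Put
\(x^*=4x+2x^2\) for every variable \(x\) of \(\mathcal S\). Then
\(\Delta=0\) for every hexagon of Definition~\ref{def:GP}.
Lemmas~\ref{lem:hexagonexists} and~\ref{lem:stripexists} provide
degenerating realizations of all blocks in \(\HH^4\), and
Proposition~\ref{prop:gluing} applies.

Now let \(P\) be arbitrary. Use any sequences from
Lemma~\ref{lem:stripexists} for the strips, and put \(\xi=\eps\) and
\(\xi'=3\eps\). Then \(\Psi\) holds, and we extend the values as before.
Every hexagon has \(\Delta=0\), except the one in
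Definition~\ref{def:GP}(3), for which
\[
 \Delta(\xi,\xi,\xi',\xi')=(\xi'-2\xi)(\xi+\xi'+3)>0 .
\]
Lemma~\ref{lem:hexagonexists} realizes this hexagon in \(\HH^5\). The
realizations of the other blocks extend to \(\HH^5\) through
\(\R^{5,1}=\R^{4,1}\oplus\R\), and remain degenerating.
Proposition~\ref{prop:gluing} applies with \(n=5\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:sufficient}, the group \(G_P\) is hyperbolic,
and by Lemma~\ref{lem:reflections} it satisfies \(\kappa(G_P)\geq4\).
Propositions~\ref{prop:necessary} and~\ref{prop:sufficient} now give the
theorem for \(n=4\). In general, set
\[
 G_{P,n}=G_P\times(\Z/2\Z)^{n-4}.
\]
Letting the second factor act by reflections in \(n-4\) new coordinates
shows that \(\kappa_{cc}(G_{P,n})\leq\kappa_{cc}(G_P)+n-4\).

For the reverse bound, note that \(G_P\) has no nontrivial finite normal
subgroup. Indeed, the fixed set of such a subgroup in the Bass--Serre
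tree is a non-empty invariant subtree. The tree has no leaves and finite
quotient, so this subtree is the whole tree. The subgroup is therefore
normal in a strip group, which is a nontrivial free product, and so is
trivial.

Suppose that \(G_{P,n}\) acts discretely and faithfully on \(\HH^d\). The
fixed set of \((\Z/2\Z)^{n-4}\) is a non-empty totally geodesic subspace
of dimension at most \(d-(n-4)\). The group \(G_P\) acts properly on it,
with finite and hence trivial kernel. Thus
\(\kappa(G_{P,n})\geq\kappa(G_P)+n-4\). Since
\(\kappa\leq\kappa_{cc}\), the theorem follows.
\end{proof}

\begin{remark}
In the proof of Proposition~\ref{prop:necessary}, the generator \(A\) of
the \(i\)-th strip has translation length \(O(1/|m_i|)\). So a discrete,
faithful action of \(G_P\) on \(\HH^4\) in which every element of
infinite order has translation length at least \(\delta\) yields a zero
of \(P\) of size \(O(1/\delta)\). Hence, even for hyperbolic groups that
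do act convex cocompactly on \(\HH^4\), the largest attainable
\(\delta\) has no computable positive lower bound in terms of a
presentation.
\end{remark}

\end{document}
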